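# Orthogonal modular varieties of dimension at least 30 are of general type

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $L$ be an even lattice of signature $(2,n)$ with type IV domain $\mathcal D$, and put $X_L=\mathrm O^+(L)\backslash\mathcal D$. Gritsenko, Hulek and Sankaran [GHS2] studied the lattices
$$II_{2,8m+2}=2U\oplus mE_8(-1),\qquad L^{(m)}_{2d}=II_{2,8m+2}\oplus\langle-2d\rangle$$
and the quotients $\mathcal F^{(m)}_{II}$ and $\mathcal F^{(m)}_{2d}$ by their stable orthogonal groups.

**Known results.**

* By [GHS2], both series are of general type for $m\ge5$. So is $\mathcal F_{2d}^{(m)}$ for $m=4$ and $d\ne1,2,4$, for $m=3$ and $d\ge1346$, and for $m=1$ and $d\ge1537488$. For $m\le2$, $\mathcal F^{(m)}_{II}$ has Kodaira dimension $-\infty$.
* Ma [Ma2] proved that all arithmetic quotients attached to rational quadratic forms of signature $(2,n)$ are of general type when $n\ge108$. He also proved that, up to scaling, only finitely many $X_L$ with $n\ge21$ or $n=17$ are not of general type. For stable orthogonal groups, the bound $n\ge42$ is stated in [Ma1].
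* Müller and Scheithauer [MS] proved that $\mathcal F_{II}^{(3)}$ is of general type. They proved the same for $\mathcal F_{II}^{(4)}$ assuming a bound on the number of chiral even unimodular lattices of rank 32.

**New results.**

**Theorem A.** *Let $V$ be a rational quadratic space of signature $(2,n)$ and $G\subset \mathrm O^+(V)$ an arithmetic subgroup.*

1. *If $n\ge30$, then $G\backslash\mathcal D$ is of general type.*
2. *There is a finite set of lattices with the following property. If $n\ge9$ and $G\backslash\mathcal D$ is not of general type, then $G$ preserves a lattice similar to one in the set.*

**Theorem B.** *For $L=L^{(m)}_{2d}$, the variety $X_L$, and hence its finite cover $\mathcal F^{(m)}_{2d}$, is of general type*

1. *for all $m\ge3$ and all $d\ge1$;*
2. *for $m=1$ and all $d\ge50000$.*

Theorem A lowers both 108 and 42 to 30. It shows unconditionally that $\mathcal F_{II}^{(4)}$ is of general type, which was the last open unimodular case. Theorem B settles every remaining case of the second series with $m\ge3$.

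We do not improve the known results for $m=2$, and we do not claim that 30 or 50000 is optimal. The optimal bound in Theorem A(1) is at least 23 (§7).

**Method.** We follow the dimension count of [GHS2], with three changes.

* We obtain high vanishing at the boundary by counting Fourier coefficients, as Tai [Tai] did for $\mathcal A_g$. This replaces the low weight cusp form (§3).
* We sharpen the reflective obstruction by using the intersections of the mirrors with one another (§4).
* In dimension 27 we use Borcherds products *with poles*, and remove the poles by the same count (§6).

## 2. Preliminaries

Throughout, $n\ge9$. Put $Q(x)=(x,x)/2$ and $A=L^\vee/L$, and let $A[c]$ be the $c$-torsion of $A$. Set
$$k=\frac n2+1,\qquad C_n=\frac{(2\pi)^k}{\Gamma(k)},\qquad \kappa=\frac{C_n}{2\sqrt{|A|}}.$$
A *modular form* means one for some finite index subgroup of $\mathrm O^+(L)$. For $Q(x)<0$ put $H_x=x^\perp\cap\mathcal D$.

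### Mirrors and cusps

A *mirror* is a divisor $H_r$ whose reflection lies in $\mathrm O^+(L)$. If $r\in L$ is primitive and $Q(r)=-j$, then $H_r$ is a mirror exactly when $x=r/j$ lies in $L^\vee$. In that case $Q(x)=-1/j$, and $x$ has order $j$ in $A$. When $j=1$ we call $r$ a *root*. Let $H$ be the reduced sum of the mirrors of roots.

Let $e\in L$ be primitive and isotropic. Normalising $z$ by $(z,e)=1$ identifies $\mathcal D$ with a tube domain $\{Z=X+iY:Y\in\mathcal C_e\}$ in $(e^\perp/e)_{\mathbb C}$, where $\mathcal C_e$ is a component of $\{Q>0\}$. Translation by $v$ is the isometry
$$t_{e,v}(x)=x+(x,e)v-(x,v)e-Q(v)(x,e)e .$$
Let $T_e=\{v:t_{e,v}\in \mathrm O^+(L)\}$. A modular form has a Fourier expansion $F=\sum_\xi c_e(\xi)\exp(2\pi i(\xi,Z))$.

We say that $F$ has *boundary order $\ge N$* if $(\xi,v)\ge N$ for all $e$, all $\xi$ with $c_e(\xi)\neq0$, and all nonzero $v\in T_e\cap\overline{\mathcal C_e}$. By the Koecher principle, every modular form has boundary order $\ge0$. These lower bounds add under products and are preserved by $\mathrm O^+(L)$.

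**Lemma 1.** *Suppose a nonzero modular form of weight $<nN$ has boundary order $\ge N$ and vanishes to order $\ge N$ on every mirror. Then $X_L$ is of general type.*

*Proof.* Taking the product of its translates, we may assume that the form is modular for $\mathrm O^+(L)$. By [GHS1, Theorem 2.1] and [Ma2, §1.1 and Appendix], $X_L$ has a projective toroidal compactification with canonical singularities and
$$K\sim_{\mathbb Q}n\lambda-B/2-\partial .$$
Here $\lambda$ is the Hodge class, which is big, $B$ is the branch divisor (the image of the mirrors), and $\partial$ is the boundary. The order of a form along the boundary divisor of a ray with primitive generator $v\in T_e$ is $\min\{(\xi,v):c_e(\xi)\ne0\}$ [Ma3, §8]. So $K$ is a positive multiple of $\lambda$ plus an effective $\mathbb Q$-divisor. ∎

### Volumes

Fix a neat subgroup $\Gamma\subset \mathrm O^+(L)$ of finite index acting trivially on $A$. The Petersson norm in weight $w$ is $\|F\|=|F(Z)|\,Q(Y)^{w/2}$. The Chern form of $\lambda$ is $\omega=-\frac i{2\pi}\partial\bar\partial\log Q(Y)$. By Mumford [Mum], integrals of powers of $\omega$ compute intersection numbers of $\lambda$, and the space of cusp forms satisfies
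$$\dim S_w(\Gamma)\sim \frac{w^n}{n!}\int_{\Gamma\backslash\mathcal D}\omega^n .$$
For a $\Gamma$-invariant sum $E$ of divisors $H_x$ with finitely many orbits, put
$$\deg E=\int_{\Gamma\backslash E}\omega^{n-1}\Big/\int_{\Gamma\backslash\mathcal D}\omega^n .$$

A nonzero $x\in L^\vee$ has *type* $(h,\mu)$ if $Q(x)=-h$ and its class in $A$ is $\mu$. For $h\ge0$ with $h\equiv-Q(\mu)\bmod 1$, the singular series is
$$\mathfrak S(h,\mu)=\sum_{c\ge1}c^{-n-2}\sum_{a\in(\mathbb Z/c)^\times}\ \sum_{x\in(\mu+L)/cL}\exp\Big(2\pi i\,\frac{a(Q(x)+h)}c\Big).$$
Let $x_z$ be the projection of $x$ to the positive plane defined by $z\in\mathcal D$.

**Siegel's formula** ([Sie], [Weil]; for (2) see [Kud]). *The mean value over $z\in\Gamma\backslash\mathcal D$ of the number of $x$ of type $(h,\mu)$ with $Q(x_z)<\rho$ is*
$$2\kappa\,\mathfrak S(h,\mu)\big((h+\rho)^{n/2}-h^{n/2}\big).\tag{1}$$
*For $h>0$, the divisor $H(h,\mu)=\sum_{x\text{ of type }(h,\mu)}H_x$ has*
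$$\deg H(h,\mu)=2\kappa\,\mathfrak S(h,\mu)\,h^{n/2}.\tag{2}$$

These formulas hold for every even lattice of signature $(2,n)$ with $n\geq 4$. No average over the genus is needed, because the spin group has strong approximation, and it and the stabilisers of nonzero vectors have Tamagawa number 1.

Note that $H=\frac12H(1,0)$. For $II_{2,26}$, formula (2) gives $\deg H=12$, the weight of the Borcherds form $\Phi_{12}$.

Expanding the square of its absolute value shows that the innermost sum in $\mathfrak S$ is at most $c^{k}|A[c]|^{1/2}$ in absolute value. Hence
$$|\mathfrak S(h,\mu)-1|\le\epsilon:=\sum_{c\ge2}\varphi(c)\,c^{-k}|A[c]|^{1/2}.\tag{3}$$
Let $\nu_j$ be the number of $\mu\in A$ of order $j$ with $jQ(\mu)\in\mathbb Z$, and put
$$\Sigma=\sum_{j\ge2}\nu_j\,j^{-n/2}.$$
By (2) and (3), $\deg H\le(1+\epsilon)\kappa$, and the remaining mirrors have total degree at most $(1+\epsilon)\kappa\Sigma$.

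### Costs

Fix a rational $b>0$, put $w=bN$, and let $N\to\infty$ through sufficiently divisible integers. A condition *costs at most $\gamma$* if it holds on a subspace of $S_w(\Gamma)$ of codimension at most $(\gamma+o(1))\dim S_w(\Gamma)$. Conditions of total cost less than 1 are satisfied simultaneously by a nonzero form, for all large such $N$.

## 3. The cost of the boundary

**Proposition 2.** *Assume that $b\ge6$, or that $b\ge3$ and $A$ has no nonzero isotropic element. Then boundary order $\ge N$ costs at most*
$$(1+\epsilon)\,\kappa\,(1+\Sigma)\,(3.63/b)^{n/2}.$$

*Proof.* Put $R=3.63\,wN/(4\pi^2)$. The constant is chosen so that $3.63>2\pi/\sqrt3$. For primitive isotropic $e$, write $(e,L)=j_e\mathbb Z$ with $j_e>0$. Then $e/j_e$ defines an isotropic element of order $j_e$ in $A$. Impose on $F\in S_w(\Gamma)$ the conditions
$$c_e(\xi)=0\quad\text{for all $e$ and all $\xi$ with }Q(\xi)<j_eR.\tag{4}$$
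Steps 1 and 2 show that (4) implies boundary order $\geq N$. Step 3 counts the conditions.

*Step 1: vectors $v\in T_e\cap\mathcal C_e$.* Write $j=j_e$ and choose $x\in L$ with $(x,e)=j$. Then
$$(t_{e,v}-1)^2x=-2jQ(v)e,\qquad Q\big((t_{e,v}-1)x\big)=j^2Q(v).$$
So $jQ(v)\ge\frac12$, and $Q(v)\ge1$ if $j=1$. If $c_e(\xi)\ne0$, the reverse Cauchy–Schwarz inequality gives
$$(\xi,v)^2\ge4Q(\xi)Q(v)\ge4R\,jQ(v).$$
Since $R>0.09\,bN^2$, this is at least $N^2$ under either hypothesis.

*Step 2: isotropic $v$.* Write $v=\alpha e'$ with $\alpha>0$, where $e,e'$ is a basis of a primitive isotropic plane $J\subset L$. Then
$$t_{e,\alpha e'}(x)=x+\alpha\big((x,e)e'-(x,e')e\big).$$
This map is unchanged if the basis of $J$ is changed by $\mathrm{SL}_2(\mathbb Z)$. Let $(J,L)=j_0\mathbb Z$. Then $v\in T_e$ forces $\alpha\ge1/j_0$. Also $j_0\le j_{e_1}$ for every primitive $e_1\in J$.

Let $F_t$ be the part of the Fourier expansion with $(\xi,e')=t$. Since $F$ is a cusp form, it suffices to show that $F_t=0$ for $0<t<j_0N$.

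The function $F_t$ is a Fourier coefficient of $F$ for the one-parameter group $\{t_{e,\alpha e'}:\alpha\in\mathbb R\}$. It therefore does not depend on the oriented basis of $J$, and
$$M:=\sup\|F_t\|\le\sup\|F\|<\infty .$$
We use a variant of Siegel's maximum principle argument (compare [PY]).

Given $z\in\mathcal D$, choose the basis of $J$ so that
$$y:=(Y,e')=\operatorname{Im}\frac{(z,e')}{(z,e)}\ge\frac{\sqrt3}2 .$$
Write $Y=yu+y'e'$ with $Q(u)=0$ and $(u,e')=1$, so that $Q(Y)=yy'$. The orthogonal complement of $\langle u,e'\rangle$ is negative definite. So every $\xi$ occurring in $F_t$ satisfies
$$(\xi,u)\ge Q(\xi)/t\ge\beta:=j_0R/t .$$
Fix $0<\delta<1$. By absolute convergence, $F_t(Z+\tau u)\exp(-2\pi i\beta\tau)$ is a bounded holomorphic function of $\tau$ on $\operatorname{Im}\tau\ge-\delta y$. The maximum principle gives
$$\|F_t\|(z)\le(1-\delta)^{-w/2}\exp(-\pi\sqrt3\,\beta\delta)\,M .$$
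Now $\pi\sqrt3\,\beta>\pi\sqrt3\,R/N>w/2$. For small $\delta$, the factor in front of $M$ is therefore less than 1, and it does not depend on $z$. Hence $M=0$.

*Step 3: counting.* Let $\Gamma_e$ be the stabiliser of $e$ in $\Gamma$, with translation lattice $T$ and linear part $\bar\Gamma_e$. At $e$, the conditions (4) amount to at most one equation for each $\bar\Gamma_e$-orbit of $\xi\in T^\vee\cap\mathcal C_e$ with $Q(\xi)<\rho:=j_eR$. We claim that the number of these orbits is at most
$$(1+o(1))\operatorname{covol}(T)\operatorname{vol}\big(\bar\Gamma_e\backslash\{\xi\in\mathcal C_e:Q(\xi)<\rho\}\big).\tag{5}$$

By [AMRT, Chapter II], $\bar\Gamma_e$ has a fundamental domain made of finitely many rational simplicial cones. On such a cone, with generators $v_i$, we have $Q(\sum x_iv_i)\gg\sum_{i<i'}x_ix_{i'}$. Fix a large constant $P$. Where all $x_i\le P\sqrt\rho$, the number of lattice points is asymptotic to the normalised volume.

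If instead, say, $x_1>P\sqrt\rho$, then $v_1$ is isotropic. The other coordinates are then $O(\rho/x_1)$ and not all zero. The number of such lattice points is
$$O\Big(\sum_{x_1>P\sqrt\rho}(\rho/x_1)^{n-1}\Big)=O(P^{2-n}\rho^{n/2}).$$
Letting $P\to\infty$ proves (5).

Now substitute
$$\xi=\frac w{4\pi}\nabla\log Q(Y)=\frac{wY}{4\pi Q(Y)}.$$
By the definition of $\omega$, the measure $(w\omega)^n/n!$ becomes $dX\,d\xi$. Since $Q(e_z)=1/(4Q(Y))$, we have $Q(\xi)=w^2Q(e_z)/(4\pi^2)$. So the main term of (5) is the integral of $(w\omega)^n/n!$ over
$$\Gamma_e\backslash\{z:\ Q((e/j_e)_z)<3.63/(j_eb)\}.$$
Sum over the $\Gamma$-orbits of pairs $\pm e$, unfold, and apply (1) with $h=0$. The cost is at most
$$\kappa\sum_{\mu\text{ isotropic}}\mathfrak S(0,\mu)\Big(\frac{3.63}{b\operatorname{ord}\mu}\Big)^{n/2}.$$
The proposition follows from (3). ∎

## 4. The cost of interior divisors

Put $g(t)=(1+t)^n-1$ and $t_+=\max(t,0)$.

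**Proposition 3.** *Let $E$ be a reduced divisor consisting of finitely many $\Gamma$-orbits of divisors $H_x$. Suppose that on each component $H_x$ the divisor $E_x=(E-H_x)|_{H_x}$ has degree at least $\sigma$, the degree being computed on $H_x$. Then vanishing to order $\ge uN$ along $E$ costs at most*
$$n\deg E\int_0^{u/b}\big(1+(1-\sigma)t\big)_+^{\,n-1}\,dt .$$
*In particular it always costs at most $g(u/b)\deg E$.*

The last bound, which is the case $\sigma=0$, is the estimate of [GHS2].

*Proof.* We first recall a Matsusaka-type inequality (compare [KM]). Let $Y$ be a normal projective variety of dimension $r$, and $M$ a very ample divisor. Let $D$ be a Weil divisor with $D\cdot M^{r-1}\le aM^r$ for an integer $a\ge0$. Then
$$h^0(D)\le\binom{a+r}{r}M^r.\tag{6}$$
For a curve this is clear. In higher dimension, a general $Y_1\in|M|$ is normal and irreducible, and $h^0(D-(a+1)M)=0$. So $h^0(D)\le\sum_{i=0}^ah^0\big(Y_1,(D-iM)|_{Y_1}\big)$, and (6) follows by induction.

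Let $V_s\subset S_w(\Gamma)$ consist of the forms vanishing to order $\ge s$ along all of $E$. For $F\in V_s$, the restriction of $F/(\,\cdot\,,x)^s$ to $H_x$ is a modular form of weight $w+s$ for the stabiliser $\Gamma_x$. It vanishes on $sE_x$. If these restrictions are zero for one component in each orbit, then $F\in V_{s+1}$.

Apply (6) on the Baily–Borel compactification of $\Gamma_x\backslash H_x$, with $M$ a fixed multiple of $\lambda$ and $D=(w+s)\lambda-sE_x$. The restrictions to $H_x$ span a space of dimension at most
$$\frac{(w+s-s\sigma)_+^{\,n-1}}{(n-1)!}\int_{\Gamma_x\backslash H_x}\omega^{n-1}+O(N^{n-2}),$$
uniformly for $0\le s<uN$. Sum over $s$ and over the orbits, and divide by $\dim S_w(\Gamma)$. ∎

Define
$$\theta_n=\frac{C_{n-1}}{\sqrt2\,C_n}\Big(1+2\big(\tfrac34\big)^{(n-1)/2}\Big),\qquad \epsilon'=\sum_{c\ge2}\varphi(c)\,c^{1/2-k}\,(2|A[c]|)^{1/2}.$$

**Lemma 4.** *For $E=H$ one may take $\sigma=(1-\epsilon')\theta_n\kappa$.*

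*Proof.* We may assume $\epsilon'<1$. Let $r$ be a root, $K=r^\perp\cap L$ and $A_K=K^\vee/K$. The lattice $K\oplus\mathbb Zr$ has index at most 2 in $L$. So $A=I^\perp/I$ for a subgroup $I\subset A_K\oplus\mathbb Z/2$ of order at most 2. This gives $2|A_K[c]|\le4|A[c]|$ for even $c$, and $|A_K[c]|=|A[c]|$ for odd $c$. By (3), the singular series of $K$ are at least $1-\epsilon'$.

Suppose $(r,L)=\mathbb Z$. Then $|A_K|=2|A|$. The roots orthogonal to $r$ contribute $\frac12H_K(1,0)$ to $E_r$. The roots $r'$ with $(r',r)=-1$ are the vectors $r/2+x$, where $x\in K^\vee$ has type $(3/4,\mu)$ for a fixed class $\mu$. They define distinct mirrors and contribute $H_K(3/4,\mu)$. Formula (2) for $K$ now gives the stated bound.

Suppose $(r,L)=2\mathbb Z$. Then $|A_K|=|A|/2$. The orthogonal roots alone contribute degree at least $(1-\epsilon')\sqrt2\,\kappa\,C_{n-1}/C_n$. This exceeds $\sigma$, because $2(3/4)^{(n-1)/2}<1$. ∎

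As a check, for $II_{2,26}$ one finds $\theta_{26}\kappa\approx13.00$, the weight of the quasi-pullback of $\Phi_{12}$ to a mirror.

**Proposition 5.** *$X_L$ is of general type if $\Xi<1$, where*
$$\Xi=(1+\epsilon)\left[\frac\kappa2\Big(1+\exp\big(\tfrac{n-1}n(1-(1-\epsilon')\theta_n\kappa)\big)\Big)+1.72\,\kappa\Sigma+\Big(\frac{3.63}n\Big)^{n/2}(\kappa+\kappa\Sigma)\right].$$

*Proof.* First take $b=n$ and put $\eta=\frac{n-1}n(1-\sigma)$. By convexity of the exponential,
$$n\int_0^{1/n}(1+(1-\sigma)t)_+^{n-1}dt\le\int_0^1\exp(\eta t)\,dt\le\frac{1+\exp\eta}2 .$$
So the first term of $\Xi$ bounds the cost of order $N$ along $H$. The second bounds the cost of the other mirrors, since $g(1/n)<1.72$. The third bounds the cost of the boundary.

The bounds in Propositions 2 and 3 are continuous in $b$. Their sum is therefore less than 1 for some rational $b<n$, and Lemma 1 applies. ∎

For $a\le1$, the function $\kappa\mapsto\kappa(1+\exp(a-a'\kappa))$ has derivative at least $1-\exp(a-2)>0$. So to bound $\Xi$ we may substitute upper bounds for $\kappa$, $\kappa\Sigma$, $\epsilon$ and $\epsilon'\le 1$, and a lower bound for $\theta_n$.

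## 5. Proof of Theorem A, and of Theorem B for large $d$

We need the following rounded values.

| $n$ | 10 | 11 | 26 | 27 | 29 | 30 | 31 | 32 |
|---|---|---|---|---|---|---|---|---|
| $C_n$ | 512.741 | 535.735 | 24.0015 | 16.2234 | 7.02995 | 4.51210 | 2.84971 | 1.77190 |

The ratio $C_{n-1}/C_n$ increases with $n$, by log-convexity of the gamma function. So for $n\ge30$, the sequence $C_n$ decreases and $\theta_n>1.1$.

### Choice of lattice

The following is a variant of the classical reduction used in [Ma2]. The group $G$ preserves a lattice, which is even after scaling $Q$. Among all $G$-stable lattices, and all positive rational scalings of $Q$ that make them even, choose $L$ with $|A|$ minimal. Since $G\backslash\mathcal D$ is a finite cover of $X_L$, it suffices to treat $X_L$.

On $L^\vee\cap j^{-1}L$, the map $x\mapsto jQ(x)$ is a homomorphism to $\frac12\mathbb Z/\mathbb Z$. Its kernel $L_j$ contains $L$, is $G$-stable, and is even for the form $jQ$. Its discriminant for that form is $j^{2k}|A|/[L_j:L]^2$. By minimality,
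$$\nu_j\le[L_j:L]\le j^k,\qquad |A[j]|\le2j^k .$$
Using also $\nu_j\le|A|$, we obtain
$$\epsilon\le\sqrt2\sum_{c\ge2}\frac{\varphi(c)}{c^{k/2}},\qquad \epsilon'\le2\sum_{c\ge2}\frac{\varphi(c)}{c^{(k-1)/2}},\qquad \kappa\Sigma\le\frac{C_n}2\sum_{j\ge2}\min\big(j^{1-k/2},\,j|A|^{-1/2}\big).\tag{7}$$

### Numerical bounds

By Milgram's formula, $|A|\le3$ forces $n-2\equiv0,\pm1,\pm2\pmod 8$. Hence $|A|\ge4$ for $n=30,31$.

The first row of the table below uses $|A[c]|\le4$ and $\sum_{j\geq2}\nu_j\le3$. The next two rows use (7).

The last two rows concern $L^{(m)}_{2d}$. There $A$ is cyclic of order $2d$, so $|A[c]|\le c$ and $\nu_j\le\varphi(j)$. With $\psi(s)=\zeta(s-1)/\zeta(s)-1$, this gives
$$\epsilon\le\psi(k-\tfrac12),\qquad\epsilon'\le\sqrt2\,\psi(k-1),\qquad\Sigma\le\psi(k-1).\tag{8}$$

| case | $\kappa\le$ | $\epsilon\le$ | $\epsilon'\le$ | $\kappa\Sigma\le$ | $\theta_n\ge$ | $\Xi<$ |
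|---|---|---|---|---|---|---|
| $n=30$, $\lvert A\rvert=4$ | 1.1281 | 0.0001 | 0.0001 | 0.0002 | 1.1356 | 0.995 |
| $n=30$, $\lvert A\rvert\ge5$ | 1.009 | 0.0061 | 0.0125 | 0.019 | 1.1356 | 0.99 |
| $n\ge31$ | 0.89 | 0.0061 | 0.0125 | 0.019 | 1.1 | 0.95 |
| $L^{(3)}_{2d}$, $d\ge29$ | 1.066 | 0.0002 | 0.0002 | 0.0002 | 1.095 | 0.99 |
| $L^{(1)}_{2d}$, $d\ge50000$ | 0.848 | 0.0193 | 0.041 | 0.025 | 0.997 | 0.995 |

Proposition 5 now proves Theorem A(1). It also proves Theorem B, except when $m=3$ and $d\le28$.

For Theorem A(2), fix $n$ with $9\le n\le29$. The series in (7) converge, since $k>5$. So $\epsilon$ and $\epsilon'$ are bounded, while $\kappa$ and $\kappa\Sigma$ tend to 0 as $|A|\to\infty$. Thus $\Xi<1$ for large $|A|$. There are only finitely many lattices of bounded rank and discriminant. ∎

## 6. The lattices $L^{(3)}_{2d}$ with $d\le28$

Now $n=27$ and $L=L_{2d}^{(3)}$. If $d=d's^2$, then $L^{(3)}_{2d'}$ is the unique even overlattice of $L$ of index $s$, so $\mathrm O^+(L)\subset\mathrm O^+(L^{(3)}_{2d'})$. We may therefore assume that $d$ is squarefree, and so $d\le26$.

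Then $A=\mathbb Z/2d$, with $Q(l)=-l^2/4d$, has no nonzero isotropic element. We have $\kappa<5.736/\sqrt d$, and $\epsilon,\Sigma<10^{-4}$ by (8).

Since $5.736\,(3.63/4.15)^{13.5}<0.95$, Proposition 2 gives a nonzero form of weight $4.15N$ and boundary order $\ge N$. As $22.8+4.15<27$, Lemma 1 reduces Theorem B to the following statement.

**Proposition 6.** *For large and sufficiently divisible $N$, there is a nonzero modular form of weight at most $22.8N$ vanishing to order $\ge N$ on every mirror.*

### The Borcherds products

Write $[l]=\zeta^l+\zeta^{-l}$. We use the standard weak Jacobi forms of weight 0 and index 1, 2, 3, which have integral coefficients ([EZ], [Gri]):
$$\begin{aligned}
\phi_1&=[1]+10+(10[2]-64[1]+108)\,q+\cdots,\\
\phi_2&=[1]+4+([3]-8[2]-[1]+16)\,q+\cdots,\\
\phi_3&=\big(\vartheta(\tau,2z)/\vartheta(\tau,z)\big)^2=([1]+2)\big(1+2([1]-[2])\,q+\cdots\big).
\end{aligned}$$
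Here $\vartheta$ is the odd Jacobi theta function. For $d=1$ put $\phi=\phi_1$. Otherwise write $d=2\alpha+3\beta$ with $\alpha\in\{0,1,2\}$, and put $\phi=\phi_2^\alpha\phi_3^\beta$. With $\Delta$ the discriminant form of weight 12, write
$$\phi/\Delta=\sum_{i\ge-1}\sum_l f(i,l)\,q^i\zeta^l,\qquad c_0=f(-1,0).$$

The theta decomposition of $\phi/\Delta$ is a weakly holomorphic form of weight $-25/2$ for the Weil representation of $L$. By [Bor, Theorem 13.3], there is a meromorphic modular form $\Psi$ of weight $f(0,0)/2$, with a character of finite order, such that
$$\operatorname{div}\Psi=\frac12\sum_{-d<l\le d}\ \sum_{i<l^2/4d}f(i,l)\,H\Big(\frac{l^2}{4d}-i,\ l\Big).\tag{9}$$
The term $(i,l)=(-1,0)$ is $c_0H$.

We have $f(i,-l)=f(i,l)$. The table lists all negative $f(i,l)$ with $0\le l\le d$ and $h=l^2/4d-i>0$.

| $d$ | $c_0$ | $f(0,0)$ | $l_0$ | $-f(0,l)$ for $l=l_0,l_0+1,\dots$ | others |
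|---|---|---|---|---|---|
| 1 | 10 | 348 | 1 | 40 | |
| 2 | 4 | 112 | 2 | 8 | |
| 3 | 2 | 52 | 2 | 2, 2 | |
| 5 | 10 | 290 | 3 | 16, 1 | |
| 6 | 6 | 168 | 3 | 12, 4 | |
| 7 | 52 | 1612 | 3 | 104, 22 | $f(1,7)=-2$ |
| 10 | 174 | 5464 | 3 | 300, 236, 44, 2 | $f(1,8)=-1$, $f(2,9)=-28$ |
| 11 | 110 | 3388 | 3 | 120, 190, 56, 5 | $f(2,10)=-5$ |
| 13 | 612 | 19480 | 3 | 324, 1164, 460, 74, 4 | $f(3,13)=-10$ |
| 14 | 392 | 12320 | 4 | 784, 405, 88, 7 | $f(2,11)=-28$ |
| 15 | 252 | 7848 | 4 | 500, 326, 90, 10 | $f(2,11)=-120$ |
| 17 | 1428 | 45594 | 4 | 2692, 2128, 732, 128, 9 | $f(2,12)=-75$ |
| 19 | 8136 | 264812 | 4 | 13976, 13544, 5560, 1280, 158, 8 | $f(2,13)=-40$ |
| 21 | 3432 | 110396 | 4 | 4200, 6552, 3472, 1054, 182, 14 | $f(2,13)=-364$ |
| 22 | 30294 | 994664 | 4 | 36656, 57728, 31042, 9860, 1924, 212, 10 | $f(2,14)=-100$ |
| 23 | 19734 | 644644 | 4 | 17912, 38816, 23273, 8232, 1818, 232, 13 | $f(2,14)=-273$ |
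| 26 | 74360 | 2449824 | 4 | 15040, 147259, 109320, 47765, 13840, 2625, 296, 15 | $f(2,15)=-440$ |

*Derivation of the table.* If $\phi=P_0+P_1q+\cdots$, then $\phi/\Delta=P_0q^{-1}+(P_1+24P_0)+\cdots$. The coefficients of $P_0$ are nonnegative, and the expansions above give all $f(0,l)$.

Terms with $i\ge1$ occur only for $d\ge5$. For these, put $s=q\zeta^2$ and expand in $\zeta^{-1}$:
$$\begin{aligned}
\phi_2&=\zeta\big((1+s)+4(1-s)^2\zeta^{-1}+(1+s)(1-s)^2\zeta^{-2}+\cdots\big),\\
\phi_3&=\zeta(1-s)^2\big(1+2(1+s)\zeta^{-1}+(1+4s+s^2)\zeta^{-2}+\cdots\big).
\end{aligned}$$
Put $t=\alpha+\beta$. Then $f(i,l)=0$ for $l>t+2i+2$. The numbers $f(i,t+2i+2)$ and $f(i,t+2i+1)$ are the coefficients of $s^{i+1}$ in, respectively,
$$(1+s)^\alpha(1-s)^{2\beta}\quad\text{and}\quad 4\alpha(1+s)^{\alpha-1}(1-s)^{2\beta+2}+2\beta(1+s)^{\alpha+1}(1-s)^{2\beta}.$$
This gives the last column. The conditions $i\ge1$, $0\le l\le\min(d,t+2i)$ and $l^2>4di$ leave only $(i,l)=(1,t+2)$ for $d=19,22,23,26$. There $f(i,l)$ equals $5205$, $9416$, $10166$ and $17175$, all positive.

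### Proof of Proposition 6

For $x\in L^\vee$ of type $(l^2/4d-i,\pm l)$, put $p(x)=\max(0,-f(i,l))/c_0$. For $x$ primitive in $L^\vee$ with $Q(x)<0$, put
$$u(x)=\delta(x)+\sum_{j\ge1}p(jx),$$
where $\delta(x)=1$ if $H_x$ is a mirror not contained in $H$, and $\delta(x)=0$ otherwise.

Let $W=f(0,0)/(2c_0)$. Suppose $F\ne0$ has weight $bN$ and vanishes to order $\ge u(x)N$ on each $H_x$. By (9), the product $\Psi^{N/c_0}F$ is holomorphic, has weight $(W+b)N$, and vanishes to order $\ge N$ on every mirror.

By (2) and Proposition 3, the conditions on $F$ cost at most
$$(1+\epsilon)\,\kappa\sum_{(h,\mu)}h^{13.5}\,g\big(u(h,\mu)/b\big),\tag{10}$$
where $(h,\mu)$ runs over the types of primitive vectors. It remains to make (10) less than 1 with $W+b\le22.8$.

For $d\le3$ the data are as follows.

| $d$ | $W$ | $b$ | types with $u\neq0$ | (10) is less than |
|---|---|---|---|---|
| 1 | 17.4 | 5.4 | $u(\frac14,1)=4$ | 0.14 |
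| 2 | 14 | 8.8 | $u(\frac12,2)=u(\frac18,\pm1)=3$ | 0.97 |
| 3 | 13 | 9.8 | $u(\frac34,3)=1$, $u(\frac13,\pm2)=2$, $u(\frac1{12},\pm1)=3$ | 0.88 |

Now let $d\ge5$. The coefficient table gives $W<16.5$, so we may take $b=6$. It also shows that:

* $p\le2$ always;
* $p\le\frac18$ if $h>\frac23$;
* $p=0$ if $h>\frac43$ or $h\in\{\frac12,\frac13\}$.

Moreover, if $\delta=1$ and $h>\frac14$, then $h=1/j$ and $\mu$ has order $j$, with $j\in\{2,3\}$.

*Types with $h\le\frac13$.* These facts give
$$u\le\begin{cases}2+\frac18&\text{if }\frac14<h\le\frac13,\\[2pt] 3+\frac18&\text{if }\frac16<h\le\frac14,\\[2pt] 1+2\sqrt{2/(3h)}+\frac18\sqrt{4/(3h)}&\text{if }h\le\frac16.\end{cases}$$
In each case $\sqrt h\,(1+u/6)<0.79$. Each $\mu$ occurs with at most one such $h$. So these types contribute at most $(1+\epsilon)\kappa\cdot2d\cdot0.79^{27}<0.11$ to (10).

*Types with $h>\frac13$.* Here $p(jx)=0$ for $j\ge2$. The only possible mirror type is $(\frac12,d)$, whose term is $2^{-13.5}g(1/6)<0.006$. The other terms sum to at most $2S_d$, where
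$$S_d=\sum h^{13.5}\,g\Big(\frac{|f(i,l)|}{6c_0}\Big)$$
is taken over the negative coefficients in row $d$ with $h=l^2/4d-i>\frac13$. Evaluating these sums, each of at most six terms, gives
$$S_5<0.05,\qquad S_6<0.08,\qquad S_d<0.03\quad(d\ge7).$$
Since $(1+\epsilon)\kappa<2.57$, the total (10) is less than $2.57\,(0.16+0.006)+0.11<0.6$.

This proves Proposition 6 and completes the proof of Theorem B. ∎

## 7. Two remarks

**A lower bound for the threshold.** Take $L=2U\oplus2E_8(-1)\oplus D_4(-1)$. Then $n=22$, $\kappa>23.7$ and $\epsilon<0.001$, so $\deg H>22$. A nonzero $N$-canonical form would give a modular form whose divisor has degree $22N$ and contains $NH$, which is impossible. Hence $X_L$ has Kodaira dimension $-\infty$. This degree argument is known; see [BBFW] and [Bar], where it is traced to Peterson. The optimal bound in Theorem A(1) therefore lies between 23 and 30.

**The lattice $II_{2,26}$.** Proposition 2 with $b=6$ gives a form of weight $6N$ and boundary order $\ge N$. Its product with $\Phi_{12}^N$ has weight $18N<26N$. By Lemma 1, this gives another proof of the theorem of [MS] that $\mathcal F^{(3)}_{II}$ is of general type.
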